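\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Uniqueness of variational vortex rings:\\ rigidity, almost every speed and flux, and exceptional parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Steady vortex rings of arbitrary thickness were constructed variationally by Fraenkel and Berger [Acta Math., 1974] and by Ni [J. Analyse Math., 1980]. Uniqueness has been known only for explicit spherical vortices, for rings close to Hill's vortex, and for thin rings. We prove that, for every convex vorticity function of polynomial growth, with or without swirl, the ring of least action is unique up to translation for almost every speed and flux. The Fraenkel--Berger ring is likewise unique for almost every speed, flux, and energy. No parameter is assumed to be small or large. For power laws, at most countably many values of one dimensionless number are excluded. For general convex functions, we show that exceptional parameters do occur. Without swirl, each of these rings, exceptional or not, is the only maximizer in Benjamin's variational principle for its own vorticity distribution and impulse. The results follow from a rigidity theorem: a solution of Morse index one is determined by its circulation and impulse.
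\end{abstract}
\maketitle

\section{Introduction}

A \textit{steady vortex ring} is an axisymmetric Euler flow with compactly supported vorticity that moves along its axis at a constant speed $W$. It carries some irrotational fluid with it, called its atmosphere. Hicks \cite{Hicks} found that the core and the atmosphere together may fill a spheroid, a revolved lemniscate, or a solid torus. Choi, Jeong, and Sim \cite{CJS} recently proved this classification for rings with a Steiner symmetric, simply connected core, and showed that the type is decided by the fluid speed at the center. Their theorem describes a given ring. This paper concerns the question that comes before it: \textit{do the physical parameters determine the ring?}

\medskip
The general existence theory is variational. One prescribes a vorticity function, the speed $W$, and a flux constant $k$, which measures the flow through the hole of the ring. In 1974, Fraenkel and Berger \cite{FB} prescribed the energy as well, and obtained a ring by constrained maximization. In 1980, Ni \cite{Ni} prescribed the vortex strength instead and used the mountain pass theorem. See also Ambrosetti and Struwe \cite{AS}, de Valeriola and Van Schaftingen \cite{dVVS} for solutions of least action, and Abe \cite{Abe} for rings with swirl. A third principle, proposed by Benjamin \cite{Ben} and studied by Burton \cite{Bur}, maximizes the energy among rearrangements of the vorticity with a given impulse. None of these constructions tells us how many rings it produces.

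\medskip
The known uniqueness theorems concern the two ends of the parameter range. For $k=0$, Amick and Fraenkel \cite{AF86} proved the uniqueness of Hill's vortex, and Fraenkel \cite{Fra} treated its swirling counterpart. For small $k$, Amick and Fraenkel \cite{AF88} proved a uniqueness theorem for Norbury's rings \cite{Nor}, whose vorticity function is a step function. Thin rings were treated by Cao et al. for the step function \cite{CQYZZ} and for powers \cite{CLQZZ}. Most recently, Qin and Zhan \cite{QZ} proved uniqueness for the step function at all sufficiently small and all sufficiently large fluxes, and left the range in between open. For $k>0$, each of these proofs perturbs an explicit limiting flow. We know of no earlier uniqueness theorem at intermediate thickness, for any vorticity function.

\medskip
Our main result is such a theorem.

\medskip
\textit{For every convex vorticity function of polynomial growth, with or without swirl, the least-action ring and the Fraenkel--Berger ring are unique up to translation, for all parameters outside a countable union of Lipschitz hypersurfaces.}

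\medskip
Without swirl, the classification of \cite{CJS} applies to these rings, so outside the exceptional set the parameters also determine the atmosphere and its type. The results are arranged as follows.

\medskip
\begin{itemize}
\item \textbf{Section~\ref{sec: setting}}: Rings, their Morse index, and the two variational problems.
\medskip
\item \textbf{Section~\ref{sec: compare}}: Comparison of two rings of Morse index one.
\begin{itemize}
\item Circulation and impulse determine the ring: Theorem~\ref{thm: rigidity}
\item Symmetry, the core, and the vortex domain: Corollary~\ref{cor: geometry}
\end{itemize}
\medskip
\item \textbf{Section~\ref{sec: unique}}: Uniqueness.
\begin{itemize}
\item \textbf{Main result}, for almost every parameter: Theorem~\ref{thm: main}
\item Power laws and the center speed: Theorem~\ref{thm: power}
\item Nondegeneracy on an open set of full measure: Theorem~\ref{thm: nondeg}
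\item Benjamin's principle, for every parameter: Theorem~\ref{thm: Benjamin}
\item The exceptional set can be nonempty: Theorem~\ref{thm: sharp}
\end{itemize}
\medskip
\item \textbf{Section~\ref{sec: open}}: Open problems.
\end{itemize}

\subsection{Mechanism of the proof and the convexity assumption}\mbox{}

\medskip
We compare two rings through their velocities on the axis of symmetry. By convexity, on each region where one stream function exceeds the other, their difference is a nonpositive direction for the second variation at the larger one. A variational ring has only one negative direction. Hence there is at most one region of each sign, and planar topology forbids four alternating signs on the axis. This stays true when one ring slides along the axis.

\medskip
The circulation is the integral of the axial velocity, and the impulse is its leading coefficient at infinity. If the impulses agree, an arbitrarily small slide lets us choose the signs at the two ends of the axis without disturbing those in between. It follows that one velocity profile lies below the other. If the circulations agree too, the profiles coincide, and then so do the rings. Finally, impulse and circulation are the derivatives of the optimal value with respect to $W$ and $k$. So two different optimizers can exist only at a corner of the optimal value.

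\medskip
Several ingredients have a history. Lin \cite{Lin} used nodal lines and translations to prove uniqueness of least-energy solutions in convex planar domains; see \cite{BCDT,CLPZZ} for the recent extension to all positive solutions. Frank and Lenzmann \cite{FL} bounded sign changes on the boundary of a half plane by counting nodal domains. Pacella \cite{Pac} combined convexity with Morse index one to compare a solution with its reflections. Deriving generic uniqueness from the differentiability of an optimal value is a classical idea, used for instance by Ma\~n\'e \cite{Mane}. It normally needs an infinite-dimensional family of perturbations. Theorem~\ref{thm: rigidity} shows that here the physical parameters are enough.

\medskip
Two limitations should be stated at once. Convexity allows all powers $s_+^p$ with $p\geq1$, but it excludes Norbury's step function, so the question of \cite{QZ} is not settled here. Also, for powers we do not know whether the countable exceptional set is empty.

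\section{Mathematical setting}\label{sec: setting}

Let $\Pi=\{(z,r):r>0\}$. Integrals $\iint$ are taken over $\Pi$ with respect to $dz\,dr$, and translations are always in $z$. Let $H$ be the completion of $C_c^\infty(\Pi)$ in the Hilbert norm
$$\nrm{\psi}^2=\iint\frac{|\nabla\psi|^2}{r}.$$
A nonnegative function is \textit{Steiner symmetric} if it is even in $z$ and nonincreasing in $z\geq0$.

\subsection{Rings with prescribed vorticity functions}\mbox{}

\medskip
Throughout the paper, $f,g:\R\to[0,\infty)$ are fixed functions such that
\begin{equation}\label{eq: A}
\begin{gathered}
f,g\text{ are convex and vanish on }(-\infty,0],\\
0<f(s)+g(s)\leq C(1+s)^{p_0}\quad\text{for }s>0,
\end{gathered}
\end{equation}
with some constants $C,p_0$. We put
$$n(r,s)=rf(s)+\frac{g(s)}r,\qquad N(r,s)=\int_0^sn(r,\sigma)\,d\sigma,$$
and usually omit the argument $r$. With $n'$ denoting the left derivative in $s$, convexity gives
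\begin{equation}\label{eq: convex}
0\leq n(s)-n(\sigma)\leq n'(s)(s-\sigma)\quad(s>\sigma),\qquad 2N(s)\leq s\,n(s).
\end{equation}

\begin{defn}[Ring]
Let $\lambda,W,k>0$ and $q=\frac12Wr^2+k$. A ring with parameters $(\lambda,W,k)$ is a nonzero weak solution $\psi\in H$ of
\begin{equation}\label{eq: ring}
-\dv\Big(\frac{\nabla\psi}r\Big)=\lambda\,n(\Psi),\qquad\Psi:=\psi-q.
\end{equation}
Its core is the set $\{\Psi>0\}$.
\end{defn}

This is the Hicks, or Grad--Shafranov, equation. The velocity
$$v^z=\frac{\partial_r\psi}r,\qquad v^r=-\frac{\partial_z\psi}r,\qquad v^\theta=\frac1r\Big(2\lambda\int_0^\Psi g\Big)^{1/2}$$
is an Euler flow traveling with speed $W$. If $g=0$, there is no swirl and the relative vorticity is $\xi=\lambda f(\Psi)$.

\medskip
We use Ni's transformation \cite{Ni,AF86}. Regard $V=\phi/r^2$ as a function on $\R\times\R^4$, with $r$ the radius in $\R^4$. Up to a constant factor, $\phi\mapsto V$ is an isometry of $H$ onto the $O(4)$-invariant functions in $\dot H^1(\R^5)$. It turns $-\dv(r^{-1}\nabla\phi)=\omega$ into $-\Delta_{\R^5}V=\omega/r$.

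Let $\X$ be the space of $\phi\in H$ for which $\omega_\phi:=-\dv(r^{-1}\nabla\phi)$ is bounded and has compact support in $\Pi$. For $\phi\in\X$, define
$$\kappa_\phi=\iint\omega_\phi,\qquad P_\phi=\frac12\iint r^2\omega_\phi,\qquad m_\phi=\frac12\iint zr^2\omega_\phi.$$
The first two are the \textit{circulation} and the \textit{impulse} (divided by $2\pi$). Here $V$ is the Newtonian potential of $\omega_\phi/r$, so it is continuous, and harmonic near the axis. The \textit{axial velocity} is
$$u_\phi(z):=2V(z,0)=\frac12\iint\frac{r'^2\,\omega_\phi(z',r')}{(r'^2+(z-z')^2)^{3/2}}\,dz'dr'.$$
It is real analytic. Integrating and expanding the kernel gives
\begin{equation}\label{eq: axis}
\int_\R u_\phi\,dz=\kappa_\phi,\qquad u_\phi(z)=\frac{P_\phi}{|z|^3}+\frac{3m_\phi\,z}{|z|^5}+O(|z|^{-5})\quad\text{as }|z|\to\infty.
\end{equation}

\begin{prop}[Regularity]\label{prop: reg}
The functional $I(\psi)=\iint N(\psi-q)$ is $C^1$ in $(\psi,W,k)\in H\times(0,\infty)^2$. It is $C^2$ if $f,g\in C^1(\R)$. Every ring is positive and $C^2$ in $\Pi$, its core has compact closure in $\Pi$, and $\psi,\partial_z\psi\in\X$.
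\end{prop}

In particular, a ring has $\kappa_\psi,P_\psi>0$. Translating it by $t$ adds $tP_\psi$ to $m_\psi$. So exactly one translate has $m_\psi=0$, and we call that one \textit{centered}.

\subsection{Morse index}\mbox{}

\medskip
The second variation at a ring $\psi$ is
$$Q(\phi)=\nrm\phi^2-\lambda\iint n'(\Psi)\phi^2,\qquad\phi\in H,$$
and $Q(\cdot,\cdot)$ denotes the associated bilinear form. By \eqref{eq: ring} and \eqref{eq: convex},
$$Q(\psi)=\lambda\iint\big(n(\Psi)-n'(\Psi)\psi\big)\psi\leq-\lambda\iint n'(\Psi)\,q\psi<0.$$

\begin{defn}
A ring has index one if $Q$ is negative definite on no two-dimensional subspace of $H$. Equivalently, $Q\geq0$ on $H_0:=\{\phi\in H:Q(\phi,\psi)=0\}$.
\end{defn}

\subsection{Two variational problems}\mbox{}

\begin{defn}
Let $W,k,\eta>0$.

\smallskip
(i) A least-action ring is a ring with parameters $(1,W,k)$ that minimizes the action $J=\frac12\nrm\cdot^2-I$ among all such rings.

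\smallskip
(ii) A Fraenkel--Berger ring is a maximizer of $I$ on the sphere $\{\psi\in H:\nrm\psi=\eta\}$.
\end{defn}

In (i), the choice $\lambda=1$ is no restriction, since $\lambda$ can be absorbed into $f$ and $g$.

\begin{prop}[Existence]\label{prop: exist}
Both problems have solutions for all $W,k,\eta>0$. A Fraenkel--Berger ring solves \eqref{eq: ring} for some $\lambda>0$. All solutions of either problem have index one.
\end{prop}

We also need the minimax description of the least action.

\begin{prop}\label{prop: rays}
Let $c(W,k)=\inf_{w\in H\setminus\{0\}}\sup_{t>0}J(tw)$.

\smallskip
(i) If $w\neq0$ and $\sup_tJ(tw)$ is finite, the supremum is attained at exactly one $t(w)>0$. Under small changes of $(w,W,k)$, it stays finite and $t(w)$ varies continuously. A ring with $\lambda=1$ has $t(\psi)=1$.

\smallskip
(ii) The least action equals $c(W,k)$. If $\sup_tJ(tw)=c(W,k)$, then $t(w)w$ is a least-action ring.

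\smallskip
(iii) If $(W_j,k_j)\to(W,k)\in(0,\infty)^2$, then any sequence of corresponding Steiner symmetric least-action rings has a subsequence converging in $H$ to a least-action ring for $(W,k)$.

\smallskip
\noindent If $g=0$ and $f=s_+^2+\Lambda(s-T)_+^2$ with $T>0$ fixed, then (i) and (iii) hold with $\Lambda\geq0$ as an additional parameter.
\end{prop}

These three propositions rest on standard arguments, which we give in Appendix~\ref{appendix}.

\section{Comparison of two rings}\label{sec: compare}

\subsection{Circulation and impulse determine the ring}\mbox{}

\medskip
No symmetry in $z$ is assumed in the following theorem.

\begin{thm}\label{thm: rigidity}
Let $\psi_1,\psi_2$ be rings of index one with the same parameters $(\lambda,W,k)$. If they have the same circulation and the same impulse, then one is a translate of the other.
\end{thm}

We prove it after three lemmas. We use the standard fact that if $\phi\in\X$ and $D$ is a component of $\{\phi\neq0\}$, then $\phi\one_D\in H$, with gradient $\one_D\nabla\phi$. We also use unique continuation \cite{Car}: if $b$ is locally bounded, a solution of $-\dv(r^{-1}\nabla\phi)=b\phi$ in $\Pi$ that vanishes on a nonempty open set vanishes identically.

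\begin{lem}\label{lem: Courant}
Let $\psi$ be a ring of index one. Let $\zeta_1,\zeta_2\in H\setminus\{0\}$ satisfy $\zeta_1\zeta_2=0$, and suppose that both vanish on a common nonempty open set. Then $Q(\zeta_1)>0$ or $Q(\zeta_2)>0$.
\end{lem}
\begin{proof}
Otherwise, since $Q(\zeta_1,\zeta_2)=0$, we have $Q\leq0$ on the plane spanned by $\zeta_1,\zeta_2$. This plane contains a nonzero $\zeta\in H_0$, which then minimizes $Q$ on $H_0$. So $Q(\zeta,\cdot)$ vanishes on $H_0$. It also vanishes on $\psi$, and hence on $H=H_0\oplus\R\psi$. That is, $-\dv(r^{-1}\nabla\zeta)=\lambda n'(\Psi)\zeta$. Unique continuation gives $\zeta=0$, a contradiction.
\end{proof}

We say that a function on $\R$ \textit{alternates} if it has strictly alternating signs at some four points $z_1<z_2<z_3<z_4$.

\begin{lem}\label{lem: alternate}
Let $\phi$ be either the difference of two rings of index one with the same parameters, or an element of the kernel of $Q$ at a ring of index one. If $\phi$ takes both signs, then $\{\phi>0\}$ and $\{\phi<0\}$ are connected. In any case, $u_\phi$ does not alternate.
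\end{lem}
\begin{proof}
In both cases $\phi\in\X$. Let $\phi=\psi_1-\psi_2$ take both signs, and let $D$ be a component of $\{\phi>0\}$. We test the difference of the two equations with $\phi\one_D$. By \eqref{eq: convex},
$$\nrm{\phi\one_D}^2=\lambda\iint_D\big(n(\Psi_1)-n(\Psi_2)\big)\phi\leq\lambda\iint_Dn'(\Psi_1)\phi^2.$$
So the second variation at $\psi_1$ is nonpositive on $\phi\one_D$. All these functions vanish on the open set $\{\phi<0\}$. By Lemma~\ref{lem: Courant}, there is only one component $D$. The same argument at $\psi_2$ shows that $\{\phi<0\}$ is connected. For a kernel element we have $Q(\phi\one_D)=0$, and the conclusion is the same.

Suppose now that $u_\phi$ alternates at $z_1<z_2<z_3<z_4$. As $\phi/r^2$ is continuous on $\overline\Pi$, the function $\phi$ has the sign of $u_\phi(z_i)$ in a small half disk about $(z_i,0)$. By connectedness, $(z_1,0)$ and $(z_3,0)$ are joined through $\Pi$ by an arc on which $\phi$ has one sign. Likewise, $(z_2,0)$ and $(z_4,0)$ are joined by an arc on which it has the other sign. These arcs must meet, by the Jordan curve theorem, which is absurd.
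\end{proof}

\begin{lem}\label{lem: Cauchy}
Let $\phi$ be as in Lemma~\ref{lem: alternate}. If $u_\phi\equiv0$, then $\phi\equiv0$.
\end{lem}
\begin{proof}
Near the origin of $\R^5$, the function $V=\phi/r^2$ is harmonic and $O(4)$-invariant. Hence $V=\sum_{j\geq0}a_j(z)r^{2j}$ with $4(j+1)(j+2)a_{j+1}=-a_j''$. Since $a_0=u_\phi/2=0$, it vanishes there. Moreover $\omega_\phi=b\phi$ with $b$ bounded, because $n$ is locally Lipschitz. Unique continuation gives $\phi\equiv0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm: rigidity}}]
We center both rings, and write $u_1,u_2$ for their axial velocities and $P$ for their common impulse. Every translate of $\psi_2$ is a ring of index one. So by Lemma~\ref{lem: alternate}, none of the functions
\begin{equation}\label{eq: dt}
d_t(z):=u_1(z)-u_2(z-t),\qquad t\in\R,
\end{equation}
alternates. By \eqref{eq: axis}, for each fixed $t$,
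\begin{equation}\label{eq: ends}
d_t(z)=-\frac{3tP\,z}{|z|^5}+O(|z|^{-5})\quad\text{as }|z|\to\infty.
\end{equation}
The functions $u_i$ are positive and tend to zero at infinity. We label them so that $\max u_1\leq\max u_2=u_2(z_*)$.

\medskip
\noindent$\blacktriangleright$ \textit{(Claim) We have $u_1\leq u_2$ on $\R$.}

\medskip
Suppose that $u_1(z_0)>u_2(z_0)$. Then $z_0\neq z_*$, and after reflecting both rings we may assume $z_0>z_*$. Since $u_1$ is analytic and not constant, we can choose $t>0$ so small that
$$z_*+t<z_0,\qquad d_t(z_0)>0,\qquad u_1(z_*+t)<\max u_1.$$
The last inequality gives $d_t(z_*+t)<0$. By \eqref{eq: ends}, $d_t$ is positive near $-\infty$ and negative near $+\infty$. So it takes the signs $+,-,+,-$ in this order. This contradiction proves the claim.

\medskip
The circulations agree, so $u_1$ and $u_2$ have the same integral by \eqref{eq: axis}. Hence $u_1=u_2$, and Lemma~\ref{lem: Cauchy} gives $\psi_1=\psi_2$.
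\end{proof}

\subsection{The core and the vortex domain}\mbox{}

\medskip
In \cite{CJS}, the \textit{vortex domain} of a ring is the largest bounded open set that the flow translates along with the ring. Theorem~4.5 of that paper concerns rings without swirl whose relative vorticity is bounded and Steiner symmetric, with a bounded and simply connected core in $\Pi$. It states that the vortex domain is a spheroid, a revolved lemniscate, or a torus, according as the center speed $v^z(0,0)$ is greater than, equal to, or less than $W$. Our rings satisfy these hypotheses.

\begin{cor}\label{cor: geometry}
A centered ring $\psi$ of index one is Steiner symmetric, $u_\psi$ is strictly decreasing on $[0,\infty)$, and the core is simply connected in $\Pi$. If $g=0$, its vortex domain is a spheroid, a revolved lemniscate, or a torus, according as $u_\psi(0)>W$, $u_\psi(0)=W$, or $u_\psi(0)<W$.
\end{cor}
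\begin{proof}
The reflection $\psi(-z,r)$ is a centered ring of index one with the same circulation and impulse. By Theorem~\ref{thm: rigidity}, $\psi$ is even.

For $a>0$, the function $\phi=\psi(z,r)-\psi(2a-z,r)$ is odd about $z=a$. By \eqref{eq: axis}, $u_\phi<0$ near $+\infty$. By Lemma~\ref{lem: alternate}, $\{\phi<0\}$ is connected, so it lies in $\{z>a\}$. By oddness, $\phi\leq0$ in $\{z>a\}$. As $a$ is arbitrary, $\psi$ is nonincreasing in $z\geq0$. So is $u_\psi$, and strictly, because it is analytic and not constant.

Let $D$ be a component of the core. Since $\dv(r^{-1}\nabla q)=0$, testing \eqref{eq: ring} with $\Psi\one_D$ gives
$$\nrm{\Psi\one_D}^2=\lambda\iint_Dn(\Psi)\Psi\leq\lambda\iint_Dn'(\Psi)\Psi^2.$$
By Lemma~\ref{lem: Courant}, the core is connected. By Steiner symmetry, it deformation retracts onto an interval of the line $z=0$. The last assertion now follows from \cite[Theorem 4.5]{CJS}.
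\end{proof}

\section{Uniqueness of variational rings}\label{sec: unique}

\subsection{Almost every parameter}\mbox{}

\begin{thm}\label{thm: main}
Let $f,g$ satisfy \eqref{eq: A}.

\smallskip
(i) The least-action ring is unique up to translation for all $(W,k)\in(0,\infty)^2$ outside a countable union of Lipschitz curves.

\smallskip
(ii) The Fraenkel--Berger ring is unique up to translation for all $(W,k,\eta)\in(0,\infty)^3$ outside a countable union of Lipschitz surfaces.

\smallskip
\noindent In particular, both exceptional sets have Lebesgue measure zero.
\end{thm}

We call $\mathbf p$ a \textit{supergradient} of a function $h$ at $x$ if $h(y)\leq h(x)+\mathbf p\cdot(y-x)+o(|y-x|)$ as $y\to x$. The next lemma is well known; compare \cite{Zaj}.

\begin{lem}\label{lem: corners}
Let $h$ be any real function on an open set $U\subset\R^d$. The points at which $h$ has two distinct supergradients are covered by countably many Lipschitz hypersurfaces.
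\end{lem}
\begin{proof}
For distinct $\mathbf a,\mathbf b\in\mathbb Q^d$ and $j\geq1$, let $S(\mathbf a,\mathbf b,j)$ be the set of $x\in U$ such that
$$h(y)-h(x)\leq\min\{\mathbf a\cdot(y-x),\,\mathbf b\cdot(y-x)\}+\tfrac14|\mathbf a-\mathbf b||y-x|$$
for all $y\in U$ with $|y-x|<1/j$. These countably many sets cover the points in question. Let $x,y$ lie in the same set, with $|x-y|<1/j$. Adding their two inequalities gives
$$|(\mathbf a-\mathbf b)\cdot(y-x)|\leq\tfrac12|\mathbf a-\mathbf b||y-x|.$$
So each set is locally contained in a Lipschitz graph over $(\mathbf a-\mathbf b)^\perp$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm: main}}]
(i) Let $\psi$ be a least-action ring at $x=(W,k)$. We show the parameters of $J$ by a subscript. At $\psi$, we have
$$\partial_WJ=\tfrac12\iint r^2n(\Psi)=P_\psi,\qquad\partial_kJ=\iint n(\Psi)=\kappa_\psi.$$
For $y$ near $x$, let $t_y$ maximize $J_y(t\psi)$. By Proposition~\ref{prop: rays}, $t_y\to1$ as $y\to x$. Since $J$ is $C^1$,
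$$c(y)\leq J_y(t_y\psi)=J_x(t_y\psi)+(P_\psi,\kappa_\psi)\cdot(y-x)+o(|y-x|),$$
and $J_x(t_y\psi)\leq c(x)$. So $(P_\psi,\kappa_\psi)$ is a supergradient of $c$ at $x$. By Proposition~\ref{prop: exist} and Theorem~\ref{thm: rigidity}, two least-action rings that are not translates give distinct supergradients. Lemma~\ref{lem: corners} applies.

\medskip
(ii) Let $M(W,k,\eta)$ be the maximum of $I$, and let $\psi$ be a maximizer with multiplier $\lambda$. The $C^1$ function
$$(W',k',\eta')\mapsto\iint N\Big(\frac{\eta'}\eta\psi-\frac12W'r^2-k'\Big)$$
lies below $M$ and touches it at $(W,k,\eta)$. Since $\lambda\iint n(\Psi)\psi=\eta^2$, it follows that
$$\lambda^{-1}(P_\psi,\kappa_\psi,-\eta)$$
is a supergradient of $-M$. This vector determines $\lambda$, $P_\psi$, and $\kappa_\psi$. We conclude as in (i).
\end{proof}

\subsection{Power laws and the center speed}\mbox{}

\medskip
We now take $n(r,s)=r^\beta s_+^p$ with $p\geq1$. The case $\beta=1$ gives rings without swirl, and $\beta=-1$ gives Beltrami rings as in \cite{Abe}. Put $\gamma=(p-1)/(3+\beta)$. Part (ii) below shows that the center speed identifies a least-action ring even at an exceptional parameter.

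\begin{thm}\label{thm: power}
(i) The least-action ring is unique up to translation for all but countably many values of $k^{1+2\gamma}/W$. The Fraenkel--Berger ring is unique up to translation for all but countably many values of $\eta^4/(Wk^3)$.

\smallskip
(ii) For every $W,k>0$, distinct centered least-action rings have distinct center speeds. The one with the larger center speed has the larger circulation and the smaller impulse.
\end{thm}
\begin{proof}
For $a,\ell>0$, the map $\psi\mapsto a\psi(\cdot/\ell)$ acts by
$$(W,k,\nrm\psi^2,I)\mapsto(a\ell^{-2}W,\ ak,\ a^2\ell^{-1}\nrm\psi^2,\ a^{p+1}\ell^{2+\beta}I).$$
It preserves Fraenkel--Berger rings. For $\ell=a^{-\gamma}$ it multiplies $J$ by $a^{2+\gamma}$, and so it preserves least-action rings. In each case, the orbits in parameter space are the level sets of the number in (i). The exceptional set is a union of these disjoint hypersurfaces. By Theorem~\ref{thm: main}, it lies in a set of $\sigma$-finite surface measure. So it contains only countably many of them, which proves (i).

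\medskip
We have $c(a^{1+2\gamma}W,ak)=a^{2+\gamma}c(W,k)$, and $(P_\psi,\kappa_\psi)$ is a supergradient of $c$. Letting $a\to1$ from both sides gives
$$(2+\gamma)\,c(W,k)=(1+2\gamma)WP_\psi+k\kappa_\psi$$
for every least-action ring. By Theorem~\ref{thm: rigidity}, two distinct centered ones can therefore be labeled so that $P_1<P_2$ and $\kappa_1>\kappa_2$. Their axial velocities are even, so $u_1(\pm z_0)>u_2(\pm z_0)$ for some $z_0>0$.

Suppose that $u_1(0)\leq u_2(0)$, and take $d_t$ as in \eqref{eq: dt} with $t>0$ small. Then $d_t(\pm z_0)>0$, while $d_t(t)=u_1(t)-u_2(0)<0$ by Corollary~\ref{cor: geometry}. Also $d_t<0$ near $+\infty$, because $P_1<P_2$. So $d_t$ alternates, contrary to Lemma~\ref{lem: alternate}.
\end{proof}

\subsection{Nondegeneracy}\mbox{}

\begin{thm}\label{thm: nondeg}
Suppose in addition to \eqref{eq: A} that $f,g\in C^1(\R)$. There is an open set $U\subset(0,\infty)^2$, whose complement has measure zero, with the following properties. For $(W,k)\in U$, the centered least-action ring $\psi$ is unique, and the kernel of $Q$ is spanned by $\partial_z\psi$. The map $(W,k)\mapsto\psi\in H$ is $C^1$ on $U$.
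\end{thm}
\begin{proof}
\textbf{Step I. The kernel at a centered ring of index one}

Differentiating \eqref{eq: ring} shows that $\partial_z\psi$ is in the kernel. It has $P_{\partial_z\psi}=0$ and $m_{\partial_z\psi}=-P_\psi$. As $\psi$ is even, the kernel splits into odd and even parts.

Let $\phi\neq0$ be an odd element. By Lemma~\ref{lem: alternate}, $z\phi$ has one sign. Since $\omega_\phi=n'(\Psi)\phi\not\equiv0$, we get $m_\phi\neq0$. So the linear functional $m$ is injective on the odd part, which is therefore $\R\,\partial_z\psi$.

Let $\phi\neq0$ be an even element. We claim that $(P_\phi,\kappa_\phi)\neq(0,0)$. Otherwise, by \eqref{eq: axis}, $u_\phi=O(|z|^{-5})$ and $\int u_\phi=0$. By Lemma~\ref{lem: Cauchy}, $u_\phi$ takes both signs. By evenness, we can choose $z_1<z_2$ with $u_\phi(z_1)<0<u_\phi(z_2)$. For small $t>0$, the axial velocity of $\phi+t\partial_z\psi$ keeps these two signs. By \eqref{eq: axis}, it is positive near $-\infty$ and negative near $+\infty$. This contradicts Lemma~\ref{lem: alternate}.

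\medskip
\noindent\textbf{Step II. Regular values}

Let $H_e\subset H$ be the even functions, and let $\mathcal T(\psi,W,k)\in H_e$ be the gradient of $J$ at $\psi\in H_e$. This is a $C^1$ map. At an even ring, $D_\psi\mathcal T$ represents $Q$, and it is a self-adjoint compact perturbation of the identity. For $\phi$ in its kernel,
$$\langle\partial_W\mathcal T,\phi\rangle=P_\phi,\qquad\langle\partial_k\mathcal T,\phi\rangle=\kappa_\phi.$$
By Step I, the full derivative $D\mathcal T$ is onto at every centered ring of index one. The zeros of $\mathcal T$ with $\psi\neq0$ and $D\mathcal T$ onto form a separable two-dimensional $C^1$ manifold. The critical points of its projection to the $(W,k)$-plane are the points where $D_\psi\mathcal T$ has a kernel. By Sard's theorem, the critical values have measure zero.

\medskip
\noindent\textbf{Step III. Openness}

Let $U$ be the set of parameters at which the centered least-action ring is unique and $D_\psi\mathcal T$ is invertible. It has full measure, by Theorem~\ref{thm: main} and Step II. Fix a point of $U$, with ring $\psi$. By Corollary~\ref{cor: geometry} and Proposition~\ref{prop: rays}(iii), all centered least-action rings at nearby parameters are close to $\psi$ in $H$. The implicit function theorem then shows that these parameters lie in $U$, and gives the $C^1$ dependence.
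\end{proof}

\subsection{Benjamin's principle}\mbox{}

\medskip
In this subsection $g=0$. A \textit{rearrangement} of $\xi\geq0$ is a function $\tilde\xi\geq0$ on $\Pi$ with the same distribution function with respect to $r\,dz\,dr$. If $\tilde\xi$ is bounded and its impulse $\frac12\iint r^3\tilde\xi$ is finite, then $\tilde\xi\in L^1\cap L^\infty(\R^5)$. So it has a stream function $\tilde\psi\in H$, defined by $\langle\tilde\psi,\phi\rangle=\iint r\tilde\xi\phi$ for $\phi\in H$. Its kinetic energy is $\pi\nrm{\tilde\psi}^2$. No parameter is excluded in the next theorem.

\begin{thm}\label{thm: Benjamin}
Let $\psi$ be any least-action or Fraenkel--Berger ring, and let $\xi=\lambda f(\Psi)$. Among all rearrangements of $\xi$ with the same impulse, the maximizers of the kinetic energy are exactly the translates of $\xi$.
\end{thm}
\begin{proof}
Let $\tilde\xi$ be such a rearrangement with $\nrm{\tilde\psi}\geq\nrm\psi$. It has the same circulation and impulse as $\xi$, so $\iint rq\tilde\xi=\iint rq\xi$. By Theorem~\ref{thm: rigidity}, it is enough to show that $\tilde\psi$ is a ring of index one with the same parameters.

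Put $F(s)=\lambda\int_0^sf$, and let $F^*$ be its Legendre transform. For $\sigma\geq0$,
\begin{equation}\label{eq: Young}
F(s)\geq s\sigma-F^*(\sigma),\qquad\text{with equality if and only if }\sigma=\lambda f(s).
\end{equation}

\noindent\textbf{[Case I]} \textit{$\psi$ is a Fraenkel--Berger ring.} Put $\hat\psi=\eta\tilde\psi/\nrm{\tilde\psi}$. By \eqref{eq: Young} with $\sigma=\tilde\xi$,
$$\lambda I(\hat\psi)\geq\eta\nrm{\tilde\psi}-\iint r\big(q\tilde\xi+F^*(\tilde\xi)\big)\geq\eta^2-\iint r\big(q\xi+F^*(\xi)\big)=\lambda I(\psi).$$
As $\psi$ is a maximizer, equality holds throughout. So $\tilde\psi=\hat\psi$ is a maximizer and $\tilde\xi=\lambda f(\tilde\psi-q)$, as required.

\medskip
\noindent\textbf{[Case II]} \textit{$\psi$ is a least-action ring.} By \eqref{eq: Young} with $\sigma=t\tilde\xi$,
$$J(t\tilde\psi)\leq-\frac{t^2}2\nrm{\tilde\psi}^2+\iint r\big(tq\tilde\xi+F^*(t\tilde\xi)\big)\leq h(t):=\iint r\Big(tq\xi+F^*(t\xi)-\frac{t^2}2\xi\psi\Big),$$
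and $h(1)=J(\psi)=c(W,k)$. Let $f^{-1}$ be the inverse of $f$ on $[0,\infty)$. Then
$$h'(t)=\iint_{\{\Psi>0\}}r\xi\Big(f^{-1}(t\xi)-tf^{-1}(\xi)+(1-t)q\Big).$$
Since $f^{-1}$ is concave and vanishes at $0$, the derivative $h'(t)$ has the strict sign of $1-t$. Thus $J(\tilde\psi)\leq c$, and $J(t\tilde\psi)<c$ for $t\neq1$. By Proposition~\ref{prop: rays}, $t(\tilde\psi)=1$ and $\tilde\psi$ is a least-action ring.
\end{proof}

\subsection{Exceptional parameters}\mbox{}

\medskip
Under \eqref{eq: A} alone, uniqueness in Theorem~\ref{thm: main}(i) cannot hold for all parameters.

\begin{thm}\label{thm: sharp}
For any $W,k>0$, there is $f\in C^1(\R)$, satisfying \eqref{eq: A} with $g=0$, that has two least-action rings at $(W,k)$ which are not translates of each other.
\end{thm}
\begin{proof}
Let $\psi_0$ be a least-action ring for $f=s_+^2$, and fix $T>\max\Psi_0$. For $\Lambda\geq0$, let $J_\Lambda$ and $c_\Lambda$ be the action and the least action for
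$$f_\Lambda(s)=s_+^2+\Lambda(s-T)_+^2.$$
The function $\psi_0$ is a ring with action $c_0$ for every $\Lambda$, so $c_\Lambda\leq c_0$. Also $c_0\geq\frac12\iint n(\Psi_0)q>0$, by \eqref{eq: ring} and \eqref{eq: convex}.

Since $H$ contains locally unbounded functions, there is $w$ with $\frac12\nrm w^2<c_0$ for which $\{w-q>T\}$ has positive measure. For large $\Lambda$ we have $J_\Lambda'(w)w<0$. Then $t(w)<1$, and so $c_\Lambda\leq\frac12\nrm w^2<c_0$. The set $\{\Lambda\geq0:c_\Lambda<c_0\}$ is therefore nonempty. It is open by Proposition~\ref{prop: rays}(i), and it does not contain $0$. So its infimum $\Lambda_*$ satisfies $c_{\Lambda_*}=c_0$, and $\psi_0$ is a least-action ring for $f_{\Lambda_*}$.

Take $\Lambda_j\downarrow\Lambda_*$ in this set, with centered least-action rings $\psi_j$. Then $\max\Psi_j>T$, since otherwise $\psi_j$ would be a ring for $f_0$ with action below $c_0$. By Proposition~\ref{prop: rays}(iii), a subsequence converges in $H$ to a least-action ring $\psi_*$ for $f_{\Lambda_*}$. By \eqref{eq: moments} below, $f_{\Lambda_j}(\Psi_j)$ converges in $L^b(\R^5)$ for every $b\in[1,\infty)$. Hence $\psi_j/r^2\to\psi_*/r^2$ uniformly. The cores then lie in a fixed bounded set, on which $\Psi_j\to\Psi_*$ uniformly. Thus $\max\Psi_*\geq T>\max\Psi_0$.
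\end{proof}

\section{Open problems}\label{sec: open}

\begin{enumerate}
\item \textbf{Every flux for power laws.}

The example in Theorem~\ref{thm: sharp} has two competing scales, whereas a power has none. We expect the countable sets in Theorem~\ref{thm: power} to be empty. For least-action rings, it would suffice to prove that $c(1,\cdot)$ is differentiable.

\medskip
\item \textbf{Norbury's rings.}

The comparison in Lemma~\ref{lem: alternate} needs convexity. Does Theorem~\ref{thm: rigidity} hold for the step function?

\medskip
\item \textbf{Hicks's transition.}

For a power law without swirl and a fixed speed, the center speed of the least-action ring is now a well-defined function of $k$ outside a countable set. Does it cross the value $W$ at most once? If so, the type of the vortex domain would change at no more than one flux.
\end{enumerate}

\appendix
\section{Proofs of Propositions~\ref{prop: reg}, \ref{prop: exist}, and \ref{prop: rays}}\label{appendix}

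We use the weighted Sobolev inequality of \cite[Section 2]{dVVS}:
$$\iint|\psi|^sr^{-2-s/2}\leq C_s\nrm\psi^s\qquad(2\leq s<\infty).$$
On $\{\psi>q\}$, the ratio $\psi/\sqrt r$ is at least a positive multiple of $\max\{r,1/r\}^{1/2}$. So for any $a\in\R$ and $b\geq0$, and all large $s$,
\begin{equation}\label{eq: moments}
r^a\psi^b\one_{\{\psi>q\}}\leq C|\psi|^sr^{-2-s/2},\qquad\iint_{\{\psi>q\}}r^a\psi^b\leq C\nrm\psi^s,
\end{equation}
locally uniformly in $(W,k)$.

\begin{proof}[Proof of Proposition~\ref{prop: reg}]
By \eqref{eq: A} and convexity, $N$, $n$, and $n'$, evaluated at $\psi-q$, are bounded by $C(r+1/r)\psi^{p_0+1}\one_{\{\psi>q\}}$. The differentiability of $I$ follows from \eqref{eq: moments}, H\"older's inequality, and dominated convergence.

For a ring, \eqref{eq: moments} gives $\lambda n(\Psi)/r\in L^b(\R^5)$ for all $b\in[1,\infty)$. Its Newtonian potential $V=\psi/r^2$ is therefore positive, bounded, and continuous, and tends to zero at infinity. So $\{\Psi\geq0\}=\{V\geq W/2+k/r^2\}$ is compact in $\Pi$. By elliptic regularity, $n(\Psi)$ is Lipschitz with compact support, and $\psi\in C^2(\Pi)$. Hence $\psi,\partial_z\psi\in\X$.
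\end{proof}

\begin{proof}[Proof of Propositions~\ref{prop: exist} and \ref{prop: rays}]
We follow \cite{FB} for the constrained problem, and the Nehari method as in \cite{dVVS,SW} for the least action. Replacing $w$ by the Steiner symmetrization of $|w|$ in $z$ does not increase $\nrm w$, since the weight depends on $r$ only (see \cite{FB}). It does not decrease $I(tw)$ for any $t>0$.

\medskip
\noindent\textbf{Step I. Weak continuity}

Let $\psi_j\rightharpoonup\psi$ in $H$, with $\psi_j$ Steiner symmetric, and let $(W_j,k_j)\to(W,k)$. By monotonicity in $z$ and the Cauchy--Schwarz inequality in $r$,
$$2|z|\,\psi_j(z,r)^2\leq\int_\R\psi_j(z',r)^2dz'\leq\frac{r^2}2\nrm{\psi_j}^2.$$
Since $q_j^2\geq2W_jk_jr^2$, the sets $\{\psi_j>q_j\}$ lie in a fixed strip $|z|\leq C$. By \eqref{eq: moments}, $(1+r)N(\psi_j-q_j)$ is bounded in $L^2$. Rellich's and Vitali's theorems give $\iint N(\psi_j-q_j)\to I(\psi)$.

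\medskip
\noindent\textbf{Step II. Rays}

For $w\neq0$, put
$$\theta(t)=\frac1t\frac d{dt}J(tw)=\nrm w^2-\iint\frac{n(tw-q)}t\,w.$$
At each point, $t\mapsto n(tw-q)$ is convex and vanishes near $t=0$. So its quotient by $t$ is nondecreasing, and strictly increasing once it is positive. Hence $\theta(0+)=\nrm w^2$, and $\theta$ has at most one zero, where it changes sign.

Suppose that $\theta$ has no zero. If $w_+\neq0$, then \eqref{eq: convex} gives
$$J(tw)\geq J(tw)-\tfrac12t^2\theta(t)\geq\tfrac12\iint n(tw-q)\,q\to\infty.$$
If $w_+=0$, then $J(tw)=\frac12t^2\nrm w^2\to\infty$. So the supremum is finite exactly when $\theta$ has a zero. A change of sign persists under perturbation, and Proposition~\ref{prop: rays}(i) follows.

By \eqref{eq: A}, there is $\delta>0$ with $n(r,s)\geq\delta s/r$ for $r,s\geq1$. Dilating a fixed function, we find $0\leq w\in C_c^\infty(\{r>1\})$ with $\nrm w^2<\delta\iint w^2/r$. For this $w$, we have $\theta<0$ for large $t$. So $c(W,k)<\infty$.

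\medskip
\noindent\textbf{Step III. Least-action rings}

Let $(W_j,k_j)\to(W,k)$, with actions $J_j$. Let $w_j$ be Steiner symmetric unit vectors such that
\begin{equation}\label{eq: minimizing}
\limsup_{j\to\infty}\,\sup_{t>0}J_j(tw_j)\leq c:=c(W,k).
\end{equation}
Along a subsequence, $w_j\rightharpoonup w$. By Step I, for every $t>0$,
$$J(tw)+\tfrac12t^2(1-\nrm w^2)=\lim_jJ_j(tw_j)\leq c.$$
Hence $w\neq0$ and $\sup_tJ(tw)=c$. Taking $t=t(w)$ gives $\nrm w=1$. So $w_j\to w$ strongly, and $t(w_j)w_j\to t(w)w$. In particular, the infimum $c$ is attained.

Now let $w$ be any function with $\sup_tJ(tw)=c$, and put $\psi=t(w)w$. For $\phi\in H$ and small $\eps$, let $t_\eps=t(\psi+\eps\phi)$. Then $t_\eps\to1$ and
\begin{equation}\label{eq: teps}
J\big(t_\eps(\psi+\eps\phi)\big)\geq c\geq J(t_\eps\psi).
\end{equation}
Dividing the difference by $\eps$ and letting $\eps\to0^\pm$ gives $J'(\psi)\phi=0$. So $\psi$ is a ring. Every ring has action at least $c$, by Step II. This proves Proposition~\ref{prop: rays}(ii) and the existence of least-action rings.

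By Step II, $c$ is upper semicontinuous. So the normalized rings in Proposition~\ref{prop: rays}(iii) satisfy \eqref{eq: minimizing}, which proves (iii). Nothing changes in Steps I--III if the parameter $\Lambda$ also converges.

\medskip
\noindent\textbf{Step IV. Fraenkel--Berger rings}

The supremum $M$ of $I$ on the ball $\{\nrm\psi\leq\eta\}$ is finite, by \eqref{eq: moments}. It is positive, because $H$ contains locally unbounded functions. By symmetrization and Step I, it is attained. At a maximizer, $I'(\psi)\psi=\iint n(\Psi)\psi>0$. So $\nrm\psi=\eta$, and $\psi$ solves \eqref{eq: ring} with $\lambda=\eta^2/\iint n(\Psi)\psi$.

\medskip
\noindent\textbf{Step V. The index}

Let $\psi$ be a ring, and put $\mathcal J=\frac12\nrm\cdot^2-\lambda I$. If $\eps_j\downarrow0$ and $h_j\to h$ in $H$, then
\begin{equation}\label{eq: second}
\limsup_{j\to\infty}\eps_j^{-2}\big(\mathcal J(\psi+\eps_jh_j)-\mathcal J(\psi)\big)\leq\tfrac12Q(h).
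\end{equation}
Indeed, the functions $\eps_j^{-2}\big(N(\Psi+\eps_jh_j)-N(\Psi)-\eps_jn(\Psi)h_j\big)$ are nonnegative. Along any subsequence with $h_j\to h$ almost everywhere, their lower limit is at least $\frac12n'(\Psi)h^2$. Fatou's lemma gives \eqref{eq: second}.

Let $\psi$ be a Fraenkel--Berger ring, and let $\phi\perp\psi$ with $\nrm\phi=\eta$. Then $\mathcal J(\psi\cos\eps+\phi\sin\eps)\geq\mathcal J(\psi)$. By \eqref{eq: second}, $Q\geq0$ on the hyperplane $\psi^\perp$, so the index is one.

Let $\psi$ be a least-action ring, and suppose that $Q(\phi)<0$ for some $\phi\in H_0$. Then $Q$ is negative definite on the plane spanned by $\psi$ and $\phi$. By \eqref{eq: second}, $\psi$ is a strict local maximum of $J$ on this plane. But for $\eps\neq0$, the points $t_\eps(\psi+\eps\phi)$ lie in the plane, differ from $\psi$, and tend to $\psi$. This contradicts \eqref{eq: teps}.
\end{proof}

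\end{document}
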